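\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PK}{\mathsf{PK}}
\newcommand{\Res}{\mathsf{Res}}
\newcommand{\SAT}{\mathrm{Sat}}
\newcommand{\REF}{\mathrm{Ref}}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Failure of Feasible Disjunction at Every Level\\ of Bounded-Depth Frege above Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A refutation system has the \emph{feasible disjunction property} if a short refutation of the union of two variable-disjoint sets of formulae implies a short refutation of one of them. Resolution has the property, and Garl\'ik showed that $\Res(k)$ lacks it for every constant $k\geq 2$. We show unconditionally that it fails for $\Res(\log)$ and for every higher level of the bounded-depth Frege hierarchy. At each level we give two sets whose union has a refutation of size $N^{O(1)}$, although each needs size $N^{\Omega(\log N/\log\log N)}$. We then generalize the result to any fixed number of sets. The subfamilies with short refutations can form an arbitrary monotone access structure. For instance, any $a$ out of $n$ variable-disjoint sets can be easy to refute together while any $a-1$ of them are hard. This is new even for $\Res(2)$, where the gap is exponential.
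\end{abstract}

\section{Introduction}

\emph{Proof complexity} asks which logical facts remain true when proofs are required to be short (see \cite{KraBook}). One of the simplest such facts concerns sets of formulae $A$ and $B$ that share no variables:
$$A\cup B\text{ is unsatisfiable}\iff A\text{ is unsatisfiable or }B\text{ is unsatisfiable}.$$
A refutation system has the (weak) \emph{feasible disjunction property} if, whenever $A\cup B$ has a refutation of size $S$, one of $A$ and $B$ has a refutation of size $S^{O(1)}$ \cite{Rudich,Pudlak}. Resolution has the property, since it cannot usefully mix the two sets of variables. It is tempting to think that mixing them can never help. However, let $A$ say that a formula $F$ is satisfiable, and let $B$ say that $F$ has a short refutation. Then $A\cup B$ is refuted by a soundness argument, which does not tell us which of the two statements is false.

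For this reason Pudl\'ak \cite{Pudlak} expected the property to fail in all but very weak systems. For strong systems the evidence is conditional: Rudich \cite{Rudich} and, for the version with many disjuncts, Kraj\'i\v{c}ek \cite{Kra26} rely on unproved hardness assumptions. Garl\'ik \cite{Garlik} proved unconditionally that the property fails for $k$-DNF resolution $\Res(k)$, for each constant $k\geq2$. These systems lie at the very bottom of the bounded-depth Frege hierarchy. What happens in the rest of it? As far as we know, the question has been open from $\Res(\log)$ upwards. Failure does not pass automatically to a stronger system, which may simply refute $A$ or $B$.

We show that the property fails at every one of these levels. Our two-set example builds on two lines of work. From Pudl\'ak, Atserias and Bonet \cite{AB}, Atserias and M\"uller \cite{AM} and Garl\'ik we take the use of refutation statements, in a form close to that of \cite{dR}. From Kraj\'i\v{c}ek \cite{Kra94} we take the substitution of Sipser functions for variables. Papamakarios \cite{Papa} has already combined these two ideas to prove that automating depth-$d$ Frege is NP-hard, and his superpolynomial lower bound is the closest predecessor of ours. To refute feasible disjunction we keep the satisfying assignment as a set of variables and carry out the soundness argument without raising the depth. We prove a quasi-polynomial lower bound, which survives semantic inferences and an additional layer of gates of fan-in $\sqrt N$.

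One might hope that some weaker form of the property remains, for example that a short refutation of three variable-disjoint sets always yields a short refutation of two of them. We show that no principle of this kind holds. This needs a further idea, because we must now prove that a hard satisfiability statement and a hard refutation statement can \emph{stay} hard when put together. We obtain this in one direction by separating their sizes, and we arrange the statements in a chain that needs only this direction.

The paper is organized as follows. Section~\ref{sec.prelim} fixes the proof systems. Section~\ref{sec.formulae} defines the formulae and gives the short refutations. Section~\ref{sec.lower} proves the lower bounds, from which Section~\ref{sec.fdp} derives the failure of feasible disjunction (Theorem~\ref{thm.two}). Section~\ref{sec.access} realizes every monotone access structure (Theorem~\ref{thm.access}). Apart from Chernoff's bound, the only result used without proof is the lower bound for the pigeonhole principle.

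\section{Preliminaries: Bounded-Depth Frege Systems}\label{sec.prelim}

Logarithms are to base $2$. Formulae are built from literals by $\bigwedge$ and $\bigvee$ of unbounded fan-in, and $\neg\varphi$ is defined by De Morgan's laws. Literals have depth $0$. A \emph{cedent} is a finite set of formulae, read as their disjunction. \emph{Size} is the number of symbols, and \emph{length} is the number of lines.

\begin{definition}[Systems $\PK_d$ and $\PK_d^k$]
A $\PK$ refutation of a set $\Gamma$ of cedents is a derivation, not necessarily tree-like, of the empty cedent from $\Gamma$ and the cedents $\{x,\neg x\}$ by the rules
$$\frac{C}{C,\varphi}\qquad
\frac{C,\varphi_1,\dots,\varphi_n}{C,\bigvee_i\varphi_i}\qquad
\frac{C,\varphi_1\quad\cdots\quad C,\varphi_n}{C,\bigwedge_i\varphi_i}\qquad
\frac{C,\varphi\qquad C,\neg\varphi}{C}.$$
In $\PK_d$ all formulae have depth at most $d$. In $\PK_d^k$ the leaves of these formulae may also be conjunctions or disjunctions of at most $k$ literals. In $\PK_{d+1/2}$ the bound $k$ is a fixed polylogarithmic function of the size of the refutation.
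\end{definition}

Up to polynomial simulation, $\PK_0$ is resolution, $\PK_0^k$ is $\Res(k)$ and $\PK_{1/2}$ is $\Res(\log)$. The lines of $\PK_d$ have depth $d+1$ when read as formulae. Our lower bounds will not depend on the particular rules.

\begin{definition}[Semantic refutation]
A \emph{$(d,k)$-formula} is a formula of depth at most $d$ whose leaves are arbitrary Boolean functions of at most $k$ variables, each counted as one symbol. A \emph{semantic $(d,k)$-refutation} of $\Gamma$ is a sequence of cedents of $(d,k)$-formulae, ending with the empty cedent, in which every line is implied by one member of $\Gamma$ or by at most two earlier lines.
\end{definition}

By introducing each conjunction one conjunct at a time, we get the following.

\begin{proposition}\label{prop.semantic}
A $\PK_d^k$ refutation of size $S$ yields a semantic $(d,k)$-refutation of size $O(S^2)$.
\end{proposition}

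Let $\PHP_L$ be the usual CNF saying that $L+1$ pigeons sit in $L$ holes with no two in the same hole. It has $L(L+1)$ variables and $O(L^3)$ clauses.

\begin{theorem}[\cite{KPW,PBI}]\label{thm.php}
For every $d$ there is $\varepsilon>0$ such that, for all large $L$, every $\PK_d$ refutation of $\PHP_L$ has size at least $2^{L^\varepsilon}$.
\end{theorem}

Throughout the paper $d$ is fixed and $N$ is sufficiently large. Implicit constants may depend on the fixed parameters.

\section{Satisfiability and refutation statements}\label{sec.formulae}

Let $F$ be a CNF in the variables $z_1,\dots,z_n$. The letter $\ell$ ranges over their literals.

\begin{definition}[Satisfiability statement]
$\SAT(F)$ has a variable $x_\ell$ for each $\ell$, and the following clauses:
$$\begin{array}{lll}
(\mathrm{S1})& \bigvee_{\ell\in C}x_\ell & \text{for }C\in F,\\[2pt]
(\mathrm{S2})& \neg x_{z_i}\lor\neg x_{\neg z_i} & \text{for }1\leq i\leq n.
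\end{array}$$
\end{definition}

\begin{definition}[Refutation statement]
Take a root $o$ on level $0$, and $N$ nodes on each of the levels $1,\dots,n$. The variables of $\REF(F)$ \emph{belonging to} a node $u$ on level $i$ are:
\begin{itemize}
\item $c_{u,\ell}$ for every $\ell$;
\item if $i<n$, $p_{u,a,v}$ for $a\in\{z_{i+1},\neg z_{i+1}\}$ and $v$ on level $i+1$;
\item if $i=n$, $s_{u,C}$ for $C\in F$.
\end{itemize}
The clauses of $\REF(F)$ are the following, for all meaningful indices:
$$\begin{array}{ll@{\qquad\quad}ll}
(\mathrm{R1})& \neg c_{o,\ell} & (\mathrm{R4})& \bigvee_{C\in F}s_{u,C}\\[2pt]
(\mathrm{R2})& \bigvee_v p_{u,a,v} & (\mathrm{R5})& \neg s_{u,C}\lor c_{u,\ell}\quad(\ell\in C)\\[2pt]
(\mathrm{R3})& \neg p_{u,a,v}\lor\neg c_{v,\ell}\lor c_{u,\ell}\quad(\ell\neq a)
\end{array}$$
\end{definition}

Intuitively, $c_{u,\ell}$ says that $\ell$ occurs in the clause at $u$. That clause is obtained by resolution on $z_{i+1}$ from the nodes to which $u$ points, or by weakening from a clause of $F$. We do not forbid tautological clauses or multiple pointers. Consequently, if $u\neq o$ and all variables belonging to $u$ are true, then all the clauses indexed by $u$ hold.

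\begin{definition}[Lifting]
Let $m=N^4$. To each variable $y$ assign \emph{gadgets} $G_{y,1},\dots,G_{y,m}$. Each gadget is a complete $m$-ary formula of depth $d$ with alternating gates and $\bigwedge$ on top; for $d=0$ it is a single variable. All leaves of all gadgets are distinct new variables. The \emph{lifts} of a clause $y_1\lor\dots\lor y_a\lor\neg w_1\lor\dots\lor\neg w_b$ are the $m^b$ cedents
$$\{G_{y_i,j}\mid i\leq a,\ j\leq m\}\cup\{\neg G_{w_1,j_1},\dots,\neg G_{w_b,j_b}\}\qquad(j_1,\dots,j_b\leq m).$$
For a set $\Gamma$ of clauses, $\Gamma^{(d)}$ is the set of all their lifts.
\end{definition}

Together, the lifts express the original clause with each $y$ read as $\bigvee_jG_{y,j}$. If the number of negative literals per clause is bounded, lifting increases the size by a factor $N^{O(1)}$. Note that $\Gamma^{(0)}$ is again a CNF.

\begin{definition}[Simple derivation]
A \emph{simple derivation} from $\Gamma$ is a resolution derivation with weakening in which every clause has at most five negative literals. For distinct variables $y,w$ of $\Gamma$, it may also use a new variable $[yw]$ with the axioms
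$$\neg[yw]\lor y,\qquad \neg[yw]\lor w,\qquad \neg y\lor\neg w\lor[yw].$$
\end{definition}

\begin{lemma}\label{lem.up}
If $\Gamma$ has a simple refutation of size $N^{O(1)}$, then $\Gamma^{(d)}$ has a refutation of size $N^{O(1)}$ in $\PK_d$ when $d\geq1$, and in $\Res(2)$ when $d=0$.
\end{lemma}

\begin{proof}
Give $[yw]$ the $m^2$ gadgets $G_{y,i}\sqcap G_{w,j}$. Here $G\sqcap G'$ is the conjunction of all conjuncts of $G$ and $G'$, which still has depth $d$ if $d\geq1$. If $d=0$, it is the term $G\land G'$. The lifts of the new axioms are weakenings of cedents
$$\{\neg(G\sqcap G'),G\},\qquad\{\neg(G\sqcap G'),G'\},\qquad\{\neg G,\neg G',G\sqcap G'\}.$$
These have polynomial-size derivations by the $\bigvee$- and $\bigwedge$-rules and weakening.

We derive all lifts of all lines in order. Weakening is immediate. Suppose $C\lor D$ is obtained from $C\lor y$ and $D\lor\neg y$, and fix a gadget for each negative literal of $C\lor D$. Take the corresponding lift of $C\lor y$, and cut each gadget $G$ of $y$ against the corresponding lift of $D\lor\neg y$ that contains $\neg G$. Each line has at most $m^{10}$ lifts, so the total size is $N^{O(1)}$.
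\end{proof}

The next proposition is the usual soundness argument \cite{Pudlak,AB}.

\begin{proposition}\label{prop.sound}
$\SAT(F)\cup\REF(F)$ has a simple refutation of size polynomial in $N$ and the size of $F$, with at most three negative literals in each clause.
\end{proposition}

\begin{proof}
Write $g_{u,\ell}$ for $[c_{u,\ell}x_\ell]$, and $T_u$ for $\bigvee_\ell g_{u,\ell}$. We derive $T_u$ for all $u$, from level $n$ to level $0$.

Let $u$ be on level $n$. For $\ell\in C\in F$, (R5) and the axioms for $g_{u,\ell}$ give $\neg s_{u,C}\lor\neg x_\ell\lor g_{u,\ell}$. Resolving these into (S1) and weakening gives $\neg s_{u,C}\lor T_u$. Then (R4) gives $T_u$.

Let $u$ be on level $i<n$, and fix $a$ and $v$. For $\ell\neq a$, (R3) and the axioms for $g_{v,\ell}$ and $g_{u,\ell}$ give $\neg p_{u,a,v}\lor\neg g_{v,\ell}\lor g_{u,\ell}$. Resolving these and the axiom $\neg g_{v,a}\lor x_a$ into $T_v$ and weakening gives $\neg p_{u,a,v}\lor x_a\lor T_u$. By (R2) we get $x_a\lor T_u$ for both values of $a$, and (S2) gives $T_u$.

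Finally, (R1) gives $\neg g_{o,\ell}$ for every $\ell$, and these clauses refute $T_o$.
\end{proof}

For Section~\ref{sec.access} we also need a pigeonhole principle that is relativized in the style of \cite{DR,Garlik}.

\begin{definition}[Formula $P_{M,t}$]
Let $v,v'$ range over $\{0,\dots,M\}$, $w$ over $\{1,\dots,M\}$ and $i$ over $\{0,\dots,t\}$. The variables of $P_{M,t}$ belonging to $v$ are the $e_{v,i}$ and the $f_{v,w}$. Writing $E_v$ for $\bigvee_ie_{v,i}$, the clauses are
$$\neg e_{0,i},\qquad E_v\lor\bigvee_wf_{v,w},\qquad E_v\lor\neg f_{v,w}\lor\neg e_{w,i},\qquad E_v\lor E_{v'}\lor\neg f_{v,w}\lor\neg f_{v',w}\quad(v\neq v').$$
\end{definition}

These clauses say that the set $V=\{v\mid E_v\text{ is false}\}$ contains $0$ and injects into $V\setminus\{0\}$, so they are unsatisfiable. For large $M>t$, the formula has at most $4M^2$ variables and $M^4$ clauses.

\section{Lower bounds}\label{sec.lower}

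In Subsection~\ref{sec.reduction} we reduce refutations of $\Gamma^{(d)}$ to refutations of the following kind. In Subsections~\ref{sec.block} and~\ref{sec.joint} we show that the latter must be long.

\begin{definition}[$t$-refutation]
Give each variable $y$ of a clause set $\Gamma$ the $t+1$ \emph{copies} $y^0,\dots,y^t$, and read $y$ as their disjunction. A \emph{$t$-refutation} of $\Gamma$ is a sequence of $t$-DNFs over the copies, ending with the constant $0$, in which every line is implied by one clause of $\Gamma$ or by at most two earlier lines.
\end{definition}

\subsection{Depth reduction}\label{sec.reduction}

We use a projection form of H\aa stad's switching lemma \cite{Hastad,RST}. We include a proof, by Razborov's encoding \cite{Razborov}, for the distribution that we need.

Let the variables be partitioned into \emph{cells}. Independently, \emph{mark} each variable with probability $\theta$ and \emph{open} each cell with probability $\theta$. The resulting projection $\rho$ sets unmarked variables to $1$, and marked variables in closed cells to $0$. The marked variables in open cells are called \emph{stars}. All stars of a cell are replaced by one new variable for that cell.

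\begin{lemma}\label{lem.proj}
Let $\kappa=\theta/(1-\theta)$, and let $f$ be a $w$-DNF with $w\kappa\leq1$. The probability that $f|_\rho$ has decision tree depth at least $t$ is at most $(12w\kappa)^t$.
\end{lemma}

\begin{proof}
Remove contradictory terms and order the others. Consider the following decision tree for $f|_\rho$. Find the first term with no false literal. If there is none, output $0$. If it has no unassigned star, output $1$. Otherwise query all cells in which it has an unassigned star, assign the answers to all stars of these cells, and repeat.

Suppose this tree has a path with at least $t$ queries. Fix such a path and keep its first $t$ queries. They fall into stages, with terms $T_1,T_2,\dots$. For a cell $X$ queried at stage $i$, let $J_X$ be the set of its stars that occur positively in $T_i$. Obtain $\rho^*$ from $\rho$ by closing these $t$ cells and unmarking the sets $J_X$. Then
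$$\Pr[\rho]=\Pr[\rho^*]\prod_X\kappa^{1+|J_X|}.$$
As advice, record for each $X$ the position in $T_i$ of one of its variables, the positions of $J_X$, the answer, and whether $X$ ends its stage.

We can recover $\rho$ from $\rho^*$ and the advice. The terms before $T_1$ have false literals under $\rho$, and these remain false under $\rho^*$. No literal of $T_1$ is false under $\rho^*$. So we can identify $T_1$. The advice then gives the cells of stage $1$, whose stars are their marked variables under $\rho^*$ together with the sets $J_X$. Reset these stars to the recorded answers. Now $T_2$ is the first term with no false literal, and we continue in the same way.

Hence $\rho\mapsto\rho^*$ is injective for each fixed advice. Summing over the advice bounds the probability by $(4w\kappa(1+\kappa)^w)^t\leq(12w\kappa)^t$.
\end{proof}

\begin{proposition}[Depth reduction]\label{prop.reduction}
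Let $\Gamma$ have $N^{O(1)}$ variables, and let $4\leq t\leq\log N$. If $\Gamma^{(d)}$ has a semantic $(d,\sqrt N)$-refutation of size $S\leq N^{t/4}$, then $\Gamma$ has a $t$-refutation of length at most $S$.
\end{proposition}

\begin{proof}
Set all variables outside the gadgets to $0$. By inserting gates of fan-in one, assume that all leaves of the formulae in the refutation are at depth exactly $d$. There are then at most $(d+1)S$ gates. We apply $d$ projections, maintaining the following after $j$ of them.
\begin{enumerate}
\item Each $\bigvee_iG_{y,i}$ is equivalent to a levelled alternating read-once formula of depth $d+1-j$ with $\bigvee$ on top. Its bottom gates have fan-in between $N^3/2$ and $m$, and its other gates have fan-in $m$. Different $y$ use disjoint variables.
\item In the refutation, every subformula at distance $d-j$ from the root of its formula has a decision tree of depth at most $\sqrt N$, and of depth at most $t$ if $j\geq1$.
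\end{enumerate}
Both hold for $j=0$. Let $j<d$. Suppose the bottom gates in (1) are conjunctions; otherwise interchange $0$ and $1$. Take their sets of inputs as cells, and let $\theta=1/N$.

By Chernoff's bound, with probability $1-o(1)$ every cell contains a marked variable, and every gate just above the bottom has at least $N^3/2$ open cells below it. Then closed cells evaluate to $0$, and open cells evaluate to their new variables. This gives (1).

Each gate of the refutation at distance $d-j-1$ from its root computes a $\sqrt N$-DNF or the negation of one. By Lemma~\ref{lem.proj}, (2) fails with probability at most $(d+1)S(24/\sqrt N)^t=o(1)$. So a suitable projection exists.

If $d\geq1$, every line has now become a $t$-DNF, and every $\bigvee_iG_{y,i}$ has become a disjunction of at least $t+1$ variables. If $d=0$, we reach the same situation by keeping each variable with probability $1/N$ and setting the others to $0$. Indeed, a leaf keeps $t$ or more of its variables with probability at most $N^{-t/2}$, and there are at most $S$ leaves.

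Finally, keep $t+1$ variables for each $y$ and set the others to $0$. Each lift of a clause is now implied by that clause, read over the copies. Substitution preserves implications, so we have a $t$-refutation.
\end{proof}

\subsection{Switching with large blocks}\label{sec.block}

The next lemma follows the covering argument of Segerlind, Buss and Impagliazzo \cite{SBI}, which Garl\'ik \cite{Garlik} adapted to refutation statements. What matters here is that each step of the induction loses only a factor logarithmic in the number of values of a block.

Let the variables be partitioned into \emph{blocks}. Each block $X$ has a set of at most $R$ assignments, called its \emph{live values}, and a distribution $\mu_X$ on all its assignments. Assume the following:
\begin{itemize}
\item[$(*)$] If a conjunction of $j\leq t$ literals over $X$ holds under some live value or some value in the support of $\mu_X$, then it has $\mu_X$-probability at least $16^{-j}$.
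\end{itemize}
A random restriction independently leaves each block \emph{live} with probability $\pi$. Otherwise the block is \emph{dead}, and gets a value drawn from $\mu_X$. A \emph{block tree} for $f$ queries live blocks and branches on their live values. It must compute the restricted $f$ whenever all live blocks take live values.

\begin{lemma}\label{lem.block}
Let $b=\lceil\log R\rceil+3$, let $j\leq t$, and let $\lambda\geq1$ be an integer with $2t\cdot32^t\lambda b^j\pi\leq1$. Any given $j$-DNF has a block tree of depth at most $\lambda b^j$, except with probability at most $2^{-\lambda}$.
\end{lemma}

\begin{proof}
We use induction on $j$. The case $j=0$ is trivial, as is the case of an empty term. Delete every term whose part in some block $X$ fails under all live values and on the whole support of $\mu_X$. Since $\pi\leq1/2$, by $(*)$ each remaining term is made true by the restriction with probability at least $32^{-t}$.

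Choose a maximal family of terms that mention pairwise disjoint sets of blocks. If it has at least $32^t\lambda$ members, one of them is made true except with probability at most $e^{-\lambda}$, and we are done.

Otherwise its members mention a set $H$ of at most $t\cdot32^t\lambda$ blocks, and $H$ meets every term. More than $\lambda$ blocks of $H$ are live with probability at most $(|H|\pi)^{\lambda+1}\leq2^{-\lambda-1}$. Condition on a restriction of $H$ with at most $\lambda$ live blocks, and query these blocks. Each of the at most $R^\lambda$ outcomes leaves a $(j-1)$-DNF on the other blocks.

Apply the induction hypothesis to each of these DNFs with $\lambda'=(b-1)\lambda$. It fails for one of them with probability at most $R^\lambda2^{-\lambda'}\leq2^{-2\lambda}\leq2^{-\lambda-1}$. Otherwise the total depth is at most $\lambda+\lambda'b^{j-1}\leq\lambda b^j$.
\end{proof}

\subsection{Joint hardness}\label{sec.joint}

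We can now show that refutation statements for small formulae stay hard in the presence of satisfiability statements for much larger ones.

\begin{proposition}[Joint hardness]\label{prop.joint}
Fix $h\geq1$. Let $t\geq4$ and $L$ be integers with $L^{12t}\leq N\leq2^L$. Let $\Delta$ be a union of at most $h$ variable-disjoint sets, each of one of the following forms:
\begin{enumerate}
\item $\REF(F)$, where $F$ is unsatisfiable and has at most $4L^2$ variables and $N$ clauses;
\item $\SAT(P_{M,t})$, where $L^{12t}\leq M\leq N$.
\end{enumerate}
Then every $t$-refutation of $\Delta$ has length greater than $2^{L^2}$.
\end{proposition}

\begin{proof}
Suppose there is a $t$-refutation of length at most $2^{L^2}$. Note that $L$ is large because $N$ is, and that $t<L$.

\paragraph{Blocks.} To \emph{set} a variable is to give the same value to all its copies. To \emph{fill} it is to give its copies a uniformly random nonzero vector in $\{0,1\}^{t+1}$. Such a vector matches any prescribed values on $i$ coordinates, $1\leq i\leq t$, with probability at least $2^{-i-1}\geq4^{-i}$.

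In $\REF(F)$, the block of a node $u$ consists of the copies of the variables belonging to $u$. Its distribution fills all these variables independently, so $(*)$ holds. If $u$ is on level $i$, a live value is determined by:
\begin{itemize}
\item a clause $D$ consisting of exactly one literal of each of $z_1,\dots,z_i$;
\item unless $u$ is on the last level, a \emph{target} $v_a$ on level $i+1$ for each $a\in\{z_{i+1},\neg z_{i+1}\}$.
\end{itemize}
This value sets $c_{u,\ell}$ to true iff $\ell\in D$, and $p_{u,a,v}$ to true iff $v=v_a$. On the last level it sets $s_{u,C}$ to true iff $C$ is the first clause of $F$ contained in $D$. There is such a clause because $F$ is unsatisfiable.

In $\SAT(P_{M,t})$, block $v$ consists of the copies of the $x_\ell$ for which the variable of $\ell$ belongs to $v$. We call block $0$ the root. A live value is determined by a \emph{target} $w\in\{1,\dots,M\}$. It sets each $x_\ell$ to the value of $\ell$ under the assignment that makes $f_{v,w}$ true and all other variables belonging to $v$ false. For the distribution, choose the $f_{v,w}$ uniformly, and choose $(e_{v,0},\dots,e_{v,t})$ uniformly among nonzero vectors. Then fill $x_\ell$ if $\ell$ is true, and set it to false otherwise.

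To check $(*)$ for this block, take a conjunction of $j$ literals and a value satisfying it. The conjunction concerns at most $j$ variables of $P_{M,t}$. With probability at least $4^{-j}$, the random choice agrees on them with the assignment underlying that value. Given this, the conjunction holds with probability at least $4^{-j}$.

In both cases there are at most $2^{4L^2}N^2\leq2^{6L^2}=:R$ live values. A \emph{group} is a nonzero level of one of the sets of form (1), or the set of non-root blocks of one of the sets of form (2).

\paragraph{The restriction.} Put $q=L^3$ and $\pi=q^{-2t-2}$. Keep the roots live, and restrict the other blocks at random. Apply Lemma~\ref{lem.block} with $\lambda=q$ and $j=t$ to each line, under each choice of live values for the roots. Its hypothesis holds because $b\leq q$ and $2t\cdot32^t\leq q^{t+1}$. The total probability of failure is at most $2^{L^2}R^h2^{-q}=o(1)$. Thus with high probability every line has a block tree of depth at most
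$$h+q^{t+1}\leq 2q^{t+1}=:W.$$
There are at most $q$ groups, each with at least $q^{4t}$ blocks. The expected number of live blocks in a group is therefore at least $q^{2t-2}\geq q^{t+2}$. By Chernoff's bound, with high probability every group has at least $10W$ live blocks. Fix a restriction with both properties, and fix such a tree for each line.

\paragraph{Positions.} A \emph{position} assigns live values to some live blocks so that:
\begin{itemize}
\item all the targets chosen are live and pairwise distinct;
\item if a node has clause $D$ and its target $v_a$ is assigned, then $v_a$ has clause $D\cup\{a\}$.
\end{itemize}
Any part of a position is a position. We need two further facts.

(a) \emph{A position with fewer than $3W$ blocks can be extended to any further live block.} If the block is a node and is already a target, it is a target exactly once, and we give it the required clause. Any other node gets an arbitrary clause of the right form. We choose its targets, if any, among the live blocks of the appropriate group that are neither assigned nor targets. This is possible because fewer than $9W$ blocks are excluded.

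(b) \emph{Every clause of $\Delta$ mentions at most two blocks, and it holds under the restriction and any position that assigns the live ones among them.} The roots are live, so their special clauses hold. A dead node $u$ satisfies (R2)--(R5), and a live node satisfies (R2), (R4) and (R5). For (R3) with $u$ live, if $p_{u,a,v}$ is true then $v$ is a target. So $v$ is live and assigned, and its clause is that of $u$ together with $a$.

In $\SAT(P_{M,t})$, the clauses (S2) hold under all values that we use. If $v$ is dead, then $E_v$ holds. If $v$ is live, it has exactly one target $w$. This $w$ is live, so all $e_{w,i}$ are false when $w$ is assigned, and $w$ is the target of no other block. This covers all clauses (S1).

\paragraph{The contradiction.} Say that a position \emph{rejects} a line if it contains a branch of that line's tree with output $0$. By (a), the empty position extends to one that rejects the last line. Take the first line rejected by some position, and shrink that position to the rejecting branch. It then has at most $W$ blocks.

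If the line is implied by a clause of $\Delta$, extend the position to the live blocks of that clause. By (b), any completion by live values satisfies the clause and falsifies the line, which is impossible. If the line is implied by at most two earlier lines, extend the position along a branch of each of their trees, using (a). Any completion by live values falsifies one of these lines. That line is therefore rejected, contrary to minimality.
\end{proof}

\section{Failure of feasible disjunction}\label{sec.fdp}

\begin{theorem}\label{thm.two}
For every $d\geq0$ there are variable-disjoint sets $A_N$ and $B_N$ of cedents of depth-$d$ formulae, of size $N^{O(1)}$, such that:
\begin{enumerate}
\item $A_N\cup B_N$ has a refutation of size $N^{O(1)}$ in $\PK_d$ if $d\geq1$, and in $\Res(2)$ if $d=0$;
\item every $\PK_d^{\sqrt N}$ refutation of $A_N$ or of $B_N$ has size $N^{\Omega(\log N/\log\log N)}$.
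\end{enumerate}
\end{theorem}

\begin{proof}
Take $\varepsilon$ from Theorem~\ref{thm.php} for depth $d+1$, and put
$$L=\lceil\log N\rceil^{\lceil2/\varepsilon\rceil},\qquad t=\left\lfloor\frac{\log N}{12\log L}\right\rfloor,\qquad A_N=\SAT(\PHP_L)^{(d)},\qquad B_N=\REF(\PHP_L)^{(d)}.$$
Item (1) follows from Proposition~\ref{prop.sound} and Lemma~\ref{lem.up}.

For $A_N$, substitute the literal $\ell$ for every variable in the gadgets of $x_\ell$. Each such gadget becomes equivalent to $\ell$, provably in $\PK_d$ in size $N^{O(1)}$. So every member of $A_N$ becomes derivable from $\PHP_L$ in size $N^{O(1)}$. A $\PK_d^{\sqrt N}$ refutation of $A_N$ of size $S$ thus gives a $\PK_{d+1}$ refutation of $\PHP_L$ of size $O(S)+N^{O(1)}$. This is at least $2^{L^\varepsilon}\geq N^{\log N}$.

For $B_N$, note that $L^{12t}\leq N\leq2^L$ and $N^{t/4}\leq2^{L^2}$. By Propositions~\ref{prop.reduction} and~\ref{prop.joint}, $B_N$ has no semantic $(d,\sqrt N)$-refutation of size at most $N^{t/4}$. Since $t=\Theta(\log N/\log\log N)$, Proposition~\ref{prop.semantic} gives the bound.
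\end{proof}

A $\PK_{d+1/2}$ refutation of size at most $N^{\log N}$ is a $\PK_d^{\sqrt N}$ refutation. Hence we have the following.

\begin{corollary}
None of the systems $\PK_d$ with $d\geq1$ and $\PK_{d+1/2}$ with $d\geq0$ has the feasible disjunction property. For $\Res(\log)$ the counterexample is a pair of CNFs.
\end{corollary}

\section{Generalization to access structures}\label{sec.access}

Given $n$ variable-disjoint sets, which subfamilies can have short refutations? In resolution they are just the subfamilies that contain an easy set. We now show that at the higher levels the only constraint is monotonicity.

\subsection{A chain in which every link is needed}

Fix $r\geq2$. Let $t\geq4$ and $L_r$ be integers, and put $L_i=L_{i+1}^{12t}$ for $0\leq i<r$. Assume that
\begin{equation}\label{eq.param}
L_0=L_r^{(12t)^r}\leq N\leq2^{L_r}.
\end{equation}
For $1\leq i\leq r-1$ let $F_i=P_{L_i,t}$, so that the formulae get smaller as $i$ grows. Take all the sets $\SAT(F_i)$ and $\REF(F_i)$ on disjoint variables.

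\begin{definition}[Chain]
For clause sets $\Gamma$ and $\Gamma'$, write $\Gamma\lor\Gamma'$ for $\{C\lor D\mid C\in\Gamma,\ D\in\Gamma'\}$. The \emph{links} of the chain are the $r$ variable-disjoint sets
$$H_0=\SAT(F_1),\qquad H_i=\REF(F_i)\lor\SAT(F_{i+1})\quad(0<i<r-1),\qquad H_{r-1}=\REF(F_{r-1}).$$
\end{definition}

\begin{lemma}\label{lem.chain}
The union of all links has a simple refutation of size $N^{O(1)}$. For each $i$, every $t$-refutation of $\bigcup_{j\neq i}H_j$ has length greater than $2^{L_r^2}$.
\end{lemma}

\begin{proof}
Suppose the clauses of $\SAT(F_i)$ have been derived, where $i<r-1$, and let $D\in\SAT(F_{i+1})$. Add $D$ to every line of the refutation of $\SAT(F_i)\cup\REF(F_i)$ from Proposition~\ref{prop.sound}. The clauses of $\REF(F_i)$ become clauses of $H_i$, so this derives $D$. Each line has at most $3+2$ negative literals. Starting from $H_0$, we thus derive $\SAT(F_{r-1})$, and we refute it together with $H_{r-1}$.

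For the lower bound, consider
$$\Delta_i=\bigcup_{1\leq j\leq i}\SAT(F_j)\ \cup\bigcup_{i<j\leq r-1}\REF(F_j).$$
For $j<i$, every clause of $H_j$ is a weakening of a clause of $\SAT(F_{j+1})$. For $j>i$, it is a weakening of a clause of $\REF(F_j)$. So a $t$-refutation of $\bigcup_{j\neq i}H_j$ is also one of $\Delta_i$.

Apply Proposition~\ref{prop.joint} with $L=L_{i+1}\geq L_r$. For $j\leq i$ we have $L^{12t}=L_i\leq L_j\leq N$. For $j>i$, the formula $F_j$ has at most $4L^2$ variables and $L^4\leq N$ clauses. So the hypotheses hold.
\end{proof}

\subsection{Arbitrary monotone patterns}

An \emph{access structure} on $\{1,\dots,n\}$ is a non-empty, upward closed family of non-empty subsets. We distribute the links as in the secret sharing scheme of Ito, Saito and Nishizeki \cite{ISN}.

\begin{theorem}\label{thm.access}
Fix $d\geq0$ and an access structure $\A$ on $\{1,\dots,n\}$ with at most $r$ maximal non-members, where $r\geq2$. There are pairwise variable-disjoint sets $\Gamma_1,\dots,\Gamma_n$ of cedents of depth-$d$ formulae, of size $N^{O(1)}$, such that $\Gamma_I=\bigcup_{j\in I}\Gamma_j$ has the following properties.
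\begin{enumerate}
\item If $I\in\A$, then $\Gamma_I$ has a refutation of size $N^{O(1)}$ in $\PK_d$ if $d\geq1$, and in $\Res(2)$ if $d=0$.
\item If $I\notin\A$, then every semantic $(d,\sqrt N)$-refutation of $\Gamma_I$, and hence every $\PK_{d+1/2}$ refutation of it, has size $N^{\Omega((\log N/\log\log N)^{1/r})}$.
\end{enumerate}
Moreover, for each constant $k\geq2$ there are pairwise variable-disjoint CNFs of size $N^{O(1)}$ that satisfy (1) with $d=0$, and for which $\Gamma_I$ needs $\Res(k)$ size $2^{N^{\Omega(1)}}$ whenever $I\notin\A$.
\end{theorem}

\begin{proof}
List the maximal non-members of $\A$ as $U_0,\dots,U_{r-1}$, with repetitions if necessary. Let $\Gamma_j$ be the union of copies of the sets $H_i^{(d)}$ with $j\notin U_i$, each copy on its own variables.

If $I\in\A$, then $I\not\subseteq U_i$ for every $i$. So $\Gamma_I$ contains a copy of every lifted link. The links are variable-disjoint, so these copies together are a renaming of $(\bigcup_iH_i)^{(d)}$. Lemmas~\ref{lem.chain} and~\ref{lem.up} give (1).

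If $I\notin\A$, then $I\subseteq U_i$ for some $i$, and $\Gamma_I$ contains no copy of link $i$. Identify the corresponding variables in the copies of each other link. This turns a semantic refutation of $\Gamma_I$ into one of $(\bigcup_{j\neq i}H_j)^{(d)}$, without increasing its size. Choose
$$L_r=\lceil\log N\rceil,\qquad t=\left\lfloor\frac1{12}\left(\frac{\log N}{\log L_r}\right)^{1/r}\right\rfloor.$$
Then (\ref{eq.param}) holds and $N^{t/4}\leq2^{L_r^2}$. By Proposition~\ref{prop.reduction} and Lemma~\ref{lem.chain}, the size exceeds $N^{t/4}$. Together with Proposition~\ref{prop.semantic}, this proves (2).

For the last statement take $d=0$, $t=\max(k,4)$ and $L_r=\lfloor N^{1/(12t)^r}\rfloor$. Again (\ref{eq.param}) holds. After identifying the copies of each link, set all but $t+1$ of the gadgets of each variable to $0$. A $\Res(k)$ refutation of $\Gamma_I$ then becomes a $t$-refutation of $\bigcup_{j\neq i}H_j$. By Lemma~\ref{lem.chain}, its length exceeds $2^{L_r^2}=2^{N^{\Omega(1)}}$.
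\end{proof}

\begin{corollary}[Thresholds]
Fix $1\leq a\leq n$. Let $Q$ be $\Res(k)$ with $k\geq2$, or $\PK_d$ with $d\geq1$, or $\PK_{d+1/2}$ with $d\geq0$. There are $n$ variable-disjoint sets of cedents such that the union of any $a$ of them has a polynomial-size $Q$-refutation, and no union of $a-1$ of them has one.
\end{corollary}

\section{Conclusions and future work}

We have shown that resolution is the only level of the bounded-depth Frege hierarchy with the feasible disjunction property. At every other level, the jointly easy subfamilies of a fixed number of variable-disjoint sets can follow any monotone pattern.

Our results leave three questions open. First, from $\Res(\log)$ upwards our gaps are quasi-polynomial, and we do not know whether they can be exponential. Second, for $d\geq1$ our examples consist of depth-$d$ formulae, and it would be good to have CNFs. Third, we compare refutations at the same depth, or with half a level added. We do not know whether a short depth-$d$ refutation of $A\cup B$ always gives a short refutation of $A$ or of $B$ at some larger constant depth. A counterexample to that statement may need different formulae, since low-depth systems can prove some bounded-depth lower bounds themselves \cite{DavisRobere}.

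\end{document}
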